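\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}

\begin{document}
\title[Oscillations of Hausdorff dimension]{Oscillations of Hausdorff dimension under parabolic implosion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d(c)$ be the Hausdorff dimension of the Julia set of $z\mapsto z^2+c$. Douady, Sentenac and Zinsmeister proved in 1997 that $d$ jumps when the real parameter $c$ crosses $\frac14$. Their work left open whether $d(c)$ has a limit as $c$ decreases to $\frac14$. We prove that it has none. More precisely, the periodic real analytic function $D$ for which
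$$
\left\{\begin{array}{rcl}
d(\frac14+\eps)&=&D(-\pi/\sqrt\eps)+o(1),\\[1mm]
d'(\frac14+\eps)&=&\frac{\pi}{2}\,\eps^{-3/2}\big(D'(-\pi/\sqrt\eps)+o(1)\big)
\end{array}\right.
$$
is not constant. In particular, infinitely many local maxima and minima of $d$ accumulate at $\frac14$. The proof does not use a computer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{An overview of the problem}
This paper is about the Hausdorff dimension $d(c)$ of the Julia set of $f_c:z\mapsto z^2+c$, for real $c$ close to $\frac14$. As $c$ increases to $\frac14$, an attracting and a repelling fixed point merge into a parabolic one. For $c>\frac14$ they leave the real axis, the critical orbit escapes between them, and the Julia set is a Cantor set. On both sides of $\frac14$ the map is hyperbolic, so $d$ is real analytic there by Ruelle's theorem \cite{Ru}. The problem is to describe how this regularity breaks down.

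A good deal is known when a parabolic parameter is reached from the side of an attracting cycle. The dimension is then continuous \cite{BZ}, \cite{McM}, and its derivative obeys a power law. This law was found by Havard and Zinsmeister \cite{HZ} for $c\nearrow\frac14$, and by Havard, Urba\'nski and Zinsmeister \cite{HUZ} for the hyperbolic dimension of $\lambda(e^z-1)$. Parabolic points with two petals are treated in \cite{Ja1} and \cite{JZ}. Jaksztas \cite{Ja3} obtained the asymptotics of the derivative along every ray ending at $\frac14$, with the single exception of the ray $c>\frac14$.

That ray is the one along which parabolic implosion takes place. Douady, Sentenac and Zinsmeister \cite{DSZ} proved that
\begin{equation}\label{dsz}
d(\tfrac14)<\liminf_{c\searrow 1/4}d(c)\le\limsup_{c\searrow 1/4}d(c)<2,
\end{equation}
and a discontinuity of the same kind occurs in the exponential family \cite{UZ3}. If $\eps\to0$ in such a way that $-\pi/\sqrt\eps$ tends to a \emph{phase} $\sigma$ modulo $1$, then $d(\frac14+\eps)$ tends to the dimension $D(\sigma)$ of a Julia--Lavaurs set. Urba\'nski and Zinsmeister \cite{UZ1} showed that $D$ is real analytic, and complex phases are studied in \cite{UZ2} and \cite{Ja2}. These works leave open whether $D$ really depends on the real phase, that is, whether the middle inequality in (\ref{dsz}) is strict. We know of no later work that decides this.

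The method of \cite{HZ} and \cite{HUZ} writes the derivative as an integral and finds a dominant part of constant sign. This cannot succeed for $D'$, whose mean is zero. One also expects the variations of $D$ to be very small. In the repelling Fatou coordinate the Julia set lies at distance at least $2$ from the real axis, which suggests a damping factor of about $e^{-4\pi}$. We shall therefore make no attempt to evaluate $D'$.

\subsection{Main result}
\begin{Th}\label{main}
There is a real analytic function $D:\R\to(\frac87,2)$ of period $1$ such that, as $\eps\searrow0$,
\begin{equation}\label{asym}
\left\{\begin{array}{rcl}
d(\frac14+\eps)&=&D(-\pi/\sqrt\eps)+o(1),\\[1mm]
d'(\frac14+\eps)&=&\frac{\pi}{2}\,\eps^{-3/2}\big(D'(-\pi/\sqrt\eps)+o(1)\big),
\end{array}\right.
\end{equation}
and this function is not constant.
\end{Th}

Since $D'$ takes both signs, we get the following at once.

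\begin{Cor}
The dimension $d(c)$ has no limit as $c\searrow\frac14$. Its limit values fill an interval of positive length, and
$$-\infty<\liminf_{\eps\searrow0}\eps^{3/2}d'(\tfrac14+\eps)<0<\limsup_{\eps\searrow0}\eps^{3/2}d'(\tfrac14+\eps)<+\infty .$$
Every interval $(\frac14,\frac14+\eps)$ contains infinitely many local maxima and local minima of $d$.
\end{Cor}

\noindent{\bf Remark:} The first formula in (\ref{asym}) and the analyticity of $D$ come from \cite{DSZ} and \cite{UZ1}, and the second formula follows from them rather easily. What is new is that $D$ is not constant. The bound $D>\frac87$ is an ingredient of the proof.

\medskip
\noindent{\bf Remark:} We obtain no lower bound for the amplitude of $D$. Nor do we settle the corresponding question for the exponential family. There the repelling axis lies in the Julia set, so the strip of complex phases used below does not exist.

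\medskip
The proof goes by contradiction. If $D$ is equal to a constant $t$, then $1$ is an eigenvalue of a transfer operator $\cM_\sigma$ for all real $\sigma$. We make $\cM_\sigma$ holomorphic in $\sigma$ by treating $z$ and $\bar z$ as independent variables, a standard device (see \cite{Ru}, \cite{JP}, \cite{Rug}). The eigenvalue then persists up to a fractal curve of phases, for which the Lavaurs map sends the critical point into the Julia set. At this curve the second derivative of $\cM_\sigma$ blows up. For the eigenvalue to stay fixed, the leading term of this blow-up has to vanish. That term is a product of two factors. If the first vanished along an arc, the Julia set would contain an analytic arc. If the second did, then by analytic continuation back to $\sigma=0$, a Cauchy integral of the conformal measure would be holomorphic at the parabolic point. A computation shows that it is not.

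\subsection{Organization of the paper}
In Section 2 we define $D$ by means of an infinite iterated function system and we prove (\ref{asym}).

In Section 3 we continue this system to complex phases, with estimates that remain uniform up to the fractal curve, and we construct $\cM_\sigma$.

In Section 4 we study the two factors just mentioned and prove the main result.

Two computations are postponed to the appendices. The first gives explicit bounds for the Fatou coordinates, and the inequality $D>\frac87$. The second evaluates the Cauchy integral near the parabolic point.

\section{The limit function $\sigma\mapsto D(\sigma)$}
The coding used in this section is a variant of those in \cite{DSZ} and \cite{UZ1}. We include proofs because we need it in this precise form. We write $A\lesssim B$ if $A/B$ is bounded above, and $A\asymp B$ if moreover $B\lesssim A$.

\subsection{Fatou coordinates}
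Let $f=f_{1/4}$, let $K$ be its filled Julia set, $K^\circ$ the interior of $K$, and $J=\partial K$. Recall that $J$ is a Jordan curve, symmetric with respect to both axes, and that each axis meets $K$ in a segment. The curve $J$ has a cusp at $\frac12$, hence at a dense set of points, so it contains no smooth arc. The disc $B(0,\frac12)$ lies in $K^\circ$, and its closure meets $J$ only at $\pm\frac12$.

Let $\HH$ be the upper half-plane, $Q'$ the open first quadrant and $Q$ the open second quadrant. We set
$$j(z)=-\bar z,\quad X=\overline Q\cap\overline B(0,2),\quad \Omega=\CC\setminus[\tfrac14,+\infty),\quad g(z)=i\sqrt{\tfrac14-z}.$$
Thus $g$ is an inverse branch of $f$, with $g(\Omega)=\HH$ and $g(\HH)=Q'$. The restriction $g|_\HH$ extends continuously and injectively to $\overline\HH$.

Put $u=z-\frac12$. The attracting and repelling Fatou coordinates conjugate $f$ to the translation by $1$, and satisfy
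\begin{equation}\label{fatou}
\begin{array}{ll}
\Phi_a=-1/u+\log(-u)+C_a+O(u), & |\arg(-u)|\le 3\pi/4,\\[1mm]
\Phi=-1/u+\log u+C_r+O(u), & |\arg u|\le 3\pi/4.
\end{array}
\end{equation}
These expansions may be differentiated, and we take $C_a$ and $C_r$ real. The map $\Phi_a$ extends to $K^\circ$, and we require $\Phi_a(0)=0$. The inverse of $\Phi$ extends to an entire function $\psi$. By Lavaurs' theorem \cite{La}, \cite{Do}, one can choose $C_r$ so that the following holds. If complex numbers $\eps\to0$ and integers $N\to+\infty$ satisfy $N-\pi/\sqrt\eps\to\sigma\in\CC$, then
\begin{equation}\label{lavaurs}
f_{1/4+\eps}^N\longrightarrow\psi(\Phi_a+\sigma)\quad\mbox{locally uniformly on $K^\circ$.}
\end{equation}

Starting from the upper half of its sector, we extend $\Phi$ by $\Phi=\Phi\circ g^n+n$ to a univalent map $\Phi:\Omega\to\HH$. We extend $\Psi=\Phi_a^{-1}$ by $\Psi(\xi)=g^n(\Psi(\xi+n))$ to a continuous injection
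$$\Psi:\overline\HH\to K^\circ\cap\overline{Q'},\qquad \Psi(\HH)\subset Q'.$$
We have $\Psi(1)=\frac14$, which is the branch point of $g$. Hence $\Psi$ is a univalent function of $\sqrt{\xi-p}$ near each integer $p\le0$, and it extends conformally near every other point of $\overline\HH$.

The map $E=\Phi\circ\Psi:\HH\to\HH$ is univalent and commutes with the translation by $1$. It extends to $\overline\HH$ by $E(\xi)=\Phi(\Psi(\xi-n))+n$, where $n>\re\xi$. From (\ref{fatou}) and periodicity we get
\begin{equation}\label{horn}
E(\xi)=\xi+C_r-C_a+i\pi+O(e^{-2\pi\im\xi}).
\end{equation}
Using $\Psi=\Phi_a^{-1}$ on the right and $\Psi=\Phi^{-1}\circ E$ on the left, we also get, on any half-plane $\{\im\xi\ge y\}$ with $y>0$,
\begin{equation}\label{psi}
|\Psi(\xi)-\tfrac12|\asymp|\xi|^{-1},\qquad|\Psi'(\xi)|\asymp|\xi|^{-2}.
\end{equation}
The next lemma is proved in the first appendix.

\begin{Lemma}\label{explicit}
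The following bounds hold.
\begin{itemize}
\item[i-] $|z|\le\sqrt5/2$ on $K$.
\item[ii-] $\im\Phi\ge2$ on $K\cap\Omega$, and $\im\Phi\le3.4$ on $\overline Q$.
\item[iii-] If $y=\im\xi\ge2$, then $|\im E(\xi)-y-\pi|\le e^{-2\pi y}$ and $\big|\log|E'(\xi)|\big|\le3e^{-2\pi y}$.
\end{itemize}
\end{Lemma}

\begin{Lemma}\label{lowest}
We have $\bigcap_n g^n(\HH)=\Psi(\HH)$. The infimum $\eta$ of $\im\Phi$ on $K\cap\Omega$ is attained at a point $x_*\in J\cap\overline Q$, and there is $\eta'>\eta$ such that $\im E(\xi)\ge\im\xi+\eta'$ on $\overline\HH$.
\end{Lemma}

\begin{proof}
The set $\Psi(\HH)$ is its own image under $g$, which gives one inclusion. Conversely, suppose that the forward orbit of $z$ stays in $\HH$. No external angle stays in $(0,\frac12)$ under doubling, so $z\in K^\circ$. Then $f^n(z)\in\Psi(\HH)$ for large $n$, and $z=g^n(f^n(z))\in\Psi(\HH)$.

Since $\Phi$ is open, $\im\Phi>\eta$ on $K^\circ\cap\Omega$. Hence $\eta':=\min_\R\im E>\eta$, and the bound for $\im E$ follows from the minimum principle. Finally, $\im\Phi\circ g=\im\Phi$, and $\HH$ is covered by $\Psi(\HH)$ and the sets $g^n(\overline Q)$, $n\ge0$. So $\eta$ is the minimum of $\im\Phi$ on $K\cap\overline Q$.
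\end{proof}

\subsection{Thermodynamic formalism}\label{thermo}
Put $E_\sigma=E-\sigma$ and
$$L_{n,k}(\xi,\sigma)=\Psi\big(n+E_\sigma^k(\xi)\big),\qquad n\in\Z,\ k\ge0.$$
For a real phase $\sigma$ we call \emph{letters} the maps
$$\alpha_n=j\circ g^n\quad(n\ge1),\qquad\beta_{n,k}=j\circ L_{n,k}(\Phi-\sigma,\sigma)\quad(n\in\Z,\ k\ge0).$$
\emph{Words} are compositions of letters. A word is \emph{ordinary} if it involves only the letters $\alpha_n$. Each letter is an anticonformal injection of $\Omega$ into $\HH$, and maps $X$ into $X\cap\overline B(0,\frac32)$. Moreover $\beta_{n,k}(\Omega)\subset Q\cap K^\circ$. By (\ref{fatou}), (\ref{horn}) and (\ref{psi}), we have on $X$
\begin{equation}\label{size}
|\alpha_n'|\asymp|\alpha_n+\tfrac12|^2\asymp n^{-2},\qquad
|\beta_{n,k}'|\asymp|\beta_{n,k}+\tfrac12|^2\asymp(1+|n|+k)^{-2}.
\end{equation}

\begin{Lemma}\label{tiling}
The images of $Q$ under the letters are disjoint subsets of $Q$, and they cover $Q$ up to a set of zero area.
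\end{Lemma}

\begin{proof}
We neglect countable unions of analytic arcs. By Lemma \ref{lowest}, $Q'$ is the disjoint union of $\Psi(\HH)$ and the sets $g^n(Q)$, $n\ge1$. The sets $\Phi(Q')+p$ increase to $\HH$ as $p\to+\infty$. Hence $\HH$ is the disjoint union of $E_\sigma(\HH)$ and the sets $\Phi(Q)-\sigma+n$, $n\in\Z$. We iterate this and note that $\bigcap_kE_\sigma^k(\HH)=\emptyset$. So the sets $n+E^k_\sigma(\Phi(Q)-\sigma)$ form a partition of $\HH$. It remains to apply $\Psi$, and then $j$.
\end{proof}

The letters contract the hyperbolic metric of $\Omega$, uniformly on $X$. By Koebe's theorem all words have uniformly bounded distortion on $X$. So we have a conformal iterated function system, and we may use the following facts from \cite{MU1}, \cite{MU2}.

\smallskip\noindent
- The pressure $P_\sigma(t)=\lim_p\frac1p\log\sum|\omega'(z)|^t$, where $\omega$ runs over the words with $p$ letters, does not depend on $z\in X$. Where it is finite, it is convex and strictly decreasing, and the error in the limit is $O(1/p)$ with a constant given by the distortion bound. The limit set has dimension $\inf\{t\,|\,P_\sigma(t)<0\}$.

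\smallskip\noindent
- We have $P_\sigma(t)=0$ if and only if there is a probability measure $m_\sigma$ on $X$ which is \emph{conformal}, that is, $m_\sigma=\sum\omega_*(|\omega'|^tm_\sigma)$, the sum being over the letters.

\smallskip\noindent
- In that case let $\cL\varphi=\sum|\omega'|^t\varphi\circ\omega$. There is a positive continuous function $h$ on $X$ such that $\cL^p\varphi\to h\int\varphi\,dm_\sigma$ uniformly, for every Lipschitz function $\varphi$.

\smallskip
By (\ref{size}), $P_\sigma(t)$ is finite for $t>1$ and tends to $+\infty$ as $t\searrow1$. A disc in $Q\cap\{\frac32<|z|<2\}$ has pairwise disjoint images under all words. So $\sum|\omega'|^2$, taken over all words, is finite, and $P_\sigma(2)<0$. We define $D(\sigma)\in(1,2)$ as the zero of $P_\sigma$. It has period $1$, because replacing $\sigma$ with $\sigma+1$ permutes the letters. The following bound is proved in the first appendix.

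\begin{Prop}\label{eightsevenths}
For every real $\sigma$ we have $D(\sigma)>\frac87$.
\end{Prop}

We shall also use the following observation. There are $2^{l-1}$ ordinary words $v=\alpha_{n_1}\cdots\alpha_{n_p}$ with $n_1+\dots+n_p=l$. For $z\in Q$ the points $\pm v(z)$, conjugated when $p$ is odd, are distinct and are mapped to $z$ by $f^l$. So they are all the $2^l$ preimages of $z$.

\subsection{The asymptotic formulas and their proof}
\begin{Prop}\label{formulas}
The function $D$ is real analytic, and (\ref{asym}) holds.
\end{Prop}

\begin{proof}
Analyticity is the usual perturbation argument, as in \cite{UZ1}. Treating $z$ and $\bar z$ as independent variables, we let $\cL$ act on bounded holomorphic functions on the product of a hyperbolic neighborhood of $X$ in $\Omega$ and its conjugate. This operator is compact, depends analytically on $(\sigma,t)$, and has $e^{P_\sigma(t)}$ as a simple eigenvalue. The implicit function theorem then applies.

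For the first formula it suffices to consider a sequence $c=\frac14+\eps\searrow\frac14$ with $N-\pi/\sqrt\eps\to\sigma$. Let $g_c(z)=i\sqrt{c-z}$. The maps $j\circ g_c^q$, $q\ge1$, form a conformal iterated function system on $X$, with the same distortion bound as before. Its limit set differs from the part of the Julia set of $f_c$ in $Q$ by a countable set. So it is enough to show that its pressure tends to $P_\sigma(t)$ for $1<t\le2$.

The maps in (\ref{lavaurs}) are increasing on $[0,\frac12)$. Inverting them, we see that $g_c^{N-n}\to\Psi(\Phi-\sigma+n)$ on a real half-line, across which these maps extend from $\HH$ by reflection. By Vitali's theorem the convergence holds on $\HH$. Composing such maps with one another and with $g_c$, we get
$$j\circ g_c^n\to\alpha_n,\qquad j\circ g_c^{(k+1)N-n}\to\beta_{n,k}\qquad\mbox{locally uniformly on $\Omega$}.$$
Fix a large finite set of letters, and consider the exponents $q$ which do not correspond to one of them. By Lemma \ref{tiling}, the union $Z_c\subset B(0,2)$ of the sets $g_c^q(X)$ for these $q$ has small area when $c$ is close to $\frac14$. Koebe's theorem, applied to $g_c^{q-1}$, gives $|(g_c^q)'(z)|\asymp|f_c(\zeta)-\zeta|$ for $z\in X$ and $\zeta=g_c^q(z)$. Hence the sum over these exponents satisfies
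$$\sum_q\sup_X|(g_c^q)'|^t\lesssim\int_{Z_c}|(\zeta-\tfrac12)^2+\eps|^{t-2}\,dA(\zeta).$$
The integrand is bounded in $L^p(B(0,2))$ for some $p>1$, so this is small. It follows that the sums over words with a given number of letters converge, and therefore so do the pressures.

We turn to the derivative. Lemma \ref{explicit} shows that $\psi(\sigma)\notin K$ for $|\im\sigma|\le1$. By (\ref{lavaurs}), the parameter $\frac14+\pi^2/\sigma^2$ is then outside the Mandelbrot set on a half-strip $\{|\im\sigma|<1,\ \re\sigma<-C\}$. There the function $\rho(\sigma)=1/d(\frac14+\pi^2/\sigma^2)$ is a minimum of positive harmonic functions, namely the ratios of Lyapunov exponent to entropy of invariant measures; this observation is Ransford's \cite{Ra}. Harnack's inequality, applied to a minimizing function, gives
$$\rho(\sigma+s)\le\rho(\sigma)+s\rho'(\sigma)+O(s^2),\qquad -\tfrac12\le s\le\tfrac12,$$
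uniformly as $\sigma\to-\infty$ in $\R$. We already know that $\rho-1/D\to0$. Taking small $s$ of both signs we get $\rho'-(1/D)'\to0$, which is the second formula.
\end{proof}

\section{Complex phases and uniform estimates}
In this section and the next we assume, in order to reach a contradiction, that
\begin{equation}\label{hyp}
D(\sigma)=t\quad\mbox{for all }\sigma\in\R .
\end{equation}
We put $a=t/4$ and $b=a+2$. Proposition \ref{eightsevenths} says exactly that
\begin{equation}\label{threshold}
a<2t-2 .
\end{equation}

\subsection{Notation}
A \emph{block} is a word $\gamma=v\beta_{n,k}$, where $v$ is ordinary and may be empty. Let $\Gamma$ be the set of blocks. We write
$$\gamma(\xi,\sigma)=v\circ j\circ L_{n,k}(\xi,\sigma),$$
so that for real $\sigma$ the block acts on $X$ by $\gamma_\sigma(z)=\gamma(\Phi(z)-\sigma,\sigma)$. By Lemma \ref{lowest}, $\gamma(\xi,\sigma)$ is defined for $\xi\in\overline\HH$ and $\im\sigma<\eta'$. One of $\gamma$ and $\bar\gamma$ is holomorphic in $(\xi,\sigma)$. We denote its $\xi$-derivative by $\dot\gamma$, and we set $r_\gamma=|\dot\gamma(i,0)|$.

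Let $U$ be the component of $K^\circ\cap\{\re z<\frac18\}$ containing $0$. It is simply connected, is relatively compact in $\Omega$, and contains $K^\circ\cap\{\re z\le0\}$. Let $\sigma_*=\Phi(x_*)$, so that $\im\sigma_*=\eta$, and let
$$\Lambda_0=\{|\re\sigma|\le|\sigma_*|+1,\ |\im\sigma|\le\eta\},\qquad Y_0=\overline\HH\cap\overline B(0,R).$$
Here $R$ is so large that $|\Phi(z)-\sigma|<R-1$ for $z\in X\cup U$ and $\sigma\in\Lambda_0$. To deal with the branch points of $\Psi$ and $E$, we use the Riemann surface $\cS$ of $\sqrt{\sin\pi\xi}$, on which $\sqrt{\xi-p}$ is a local coordinate at each integer $p$. We fix a branch of the root on $\HH$, and thereby regard $Y_0$ as a compact subset of $\cS$.

For a holomorphic function $\varphi$ without zeros on a simply connected domain, we write $[\varphi](z,w)=\varphi(z)^{t/2}\,\overline{\varphi(w)^{t/2}}$, with the same branch in both factors.

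\subsection{Uniform estimates for the blocks}
\begin{Lemma}\label{extension}
There are a connected open neighborhood $Y$ of $Y_0$ in $\cS$ and an open rectangle $\Lambda\supset\Lambda_0$, symmetric with respect to $\R$, such that every block extends holomorphically or antiholomorphically to $Y\times\Lambda$. Moreover the following hold uniformly in $\gamma$.
\begin{itemize}
\item[i-] The set $T_\gamma=\gamma(Y\times\Lambda)$ lies in $U$, and has bounded diameter in the hyperbolic metric of $U$.
\item[ii-] Outside fixed small neighborhoods of the integers, $|\dot\gamma|\asymp r_\gamma$.
\item[iii-] In the neighborhood of an integer $p$, either $\dot\gamma=C_\gamma$ or $\dot\gamma=(\xi-p)^{-1/2}C_\gamma$, where $C_\gamma$ is holomorphic in $(\sqrt{\xi-p},\sigma)$ and $|C_\gamma|\asymp r_\gamma$.
\end{itemize}
\end{Lemma}

\begin{proof}
Choose a neighborhood $O\Subset\Omega$ of $K\cap\overline Q$ such that $O$ and $\alpha_1(O)$ lie in $\{\re z<\frac18\}$. Every nonempty ordinary word other than $\alpha_1$ maps $\Omega$ into $Q$. So all ordinary words map $O\cap K^\circ$ into $K^\circ\cap\{\re z<\frac18\}$, and they have bounded distortion on $O$. It is thus enough to extend the maps $j\circ L_{n,k}$, with values in $O\cap K^\circ$, so that ii- and iii- hold. Indeed $T_\gamma\subset U$ then follows by connectedness, and the bound on the diameter follows from the Schwarz--Pick lemma after shrinking $Y$ and $\Lambda$.

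Suppose $k\ge1$. The map $E$ extends to a locally univalent map near $Y_0$ in $\cS$. Since $\eta'>\eta$, we may take $Y$ and $\Lambda$ so small that $\im E_\sigma^k(\xi)\gtrsim k$ on $Y\times\Lambda$. Then $L_{n,k}$ takes its values in $\Psi(\HH)$. By (\ref{horn}) we have $|n+E_\sigma^k(\xi)|\asymp|n|+k$ and $|(E_\sigma^k)'(\xi)|\asymp|E'(\xi)|$. So (\ref{psi}) gives $|\partial_\xi L_{n,k}|\asymp(|n|+k)^{-2}|E'(\xi)|$, as required.

Suppose $k=0$, and fix a large $n_0$. For $n\ge n_0$, the point $\Psi(\xi+n)$ lies in the attracting petal, close to $\frac12$, and the derivative is comparable to $n^{-2}$. For $n\le-n_0$ we have $L_{n,0}=g^{|n|-n_0}\circ L_{-n_0,0}$. Here $L_{-n_0,0}$ maps a neighborhood of $Y_0$ into a compact subset of $Q'\cap K^\circ$, where the iterates of $g$ have bounded distortion. We are left with finitely many maps $L_{n,0}$, and for each of them the claim follows from the local description of $\Psi$.
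\end{proof}

We call $\gamma$ \emph{singular} if the second case of iii- occurs at $p=0$. For instance $\beta_{0,0}$ is singular. By i- and Koebe's theorem,
\begin{equation}\label{harnack}
|\varphi(z)|\asymp|\varphi(z')|\quad\mbox{for $z,z'\in T_\gamma$, if $\varphi:U\to\CC\setminus\{0\}$ is univalent.}
\end{equation}

We now choose the set of phases. Let $V$ be a small Jordan neighborhood of $x_*$ in which $J$ is a crosscut. Then $V\cap K^\circ\subset U$. Put
$$\Sigma_0=\{|\re\sigma|<|\sigma_*|+1,\ -1<\im\sigma<\eta\},$$
$$\Sigma=\Sigma_0\cup\Phi(V\setminus K),\qquad I=\Phi(V\cap J).$$
The rectangle $\Sigma_0$ meets $\Phi(V)$ and misses $\Phi(V\cap K)$. So $\Sigma$ is a domain containing $0$, and $I$ is a free arc of its boundary. We have
\begin{equation}\label{avoid}
\Phi(z)-\sigma\notin\Z\qquad\mbox{for }z\in K^\circ\cap\Omega,\ \sigma\in\Sigma\cup I .
\end{equation}
For $\sigma\in\Sigma_0$ this holds because $\im\Phi(z)>\eta$. For $\sigma=\Phi(x)$ with $x\notin K^\circ$, it holds because neither of $x$, $z$ is the image of the other under an iterate of $g$.

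If $V$ is small, then $\Phi(0)-\sigma\in\HH$ for all $\sigma\in\Sigma\cup I$. Starting from this value, we lift $z\mapsto\Phi(z)-\sigma$ to a map $U\to\cS$, which is possible by (\ref{avoid}). The lift is continuous in $(z,\sigma)$. For $\sigma\in\Sigma_0\cup\{\sigma_*\}$ its values lie in $Y_0$. Any other $\sigma$ is joined to $\sigma_*$ by a path in the small set $\Phi(V\setminus K^\circ)$. So if $V$ is small enough, all the lifts take their values in one compact subset of $Y$, and $\overline\Sigma\subset\Lambda$. We fix such a $V$, small enough also that iii- applies with $p=0$ when $|\xi|\le2\operatorname{diam}\Phi(V)$.

\subsection{Conformal measures}
Let $\sigma\in\Sigma\cap\R$. By bounded distortion, the total $m_\sigma$-mass of the ordinary words with $p$ letters decreases geometrically with $p$. Hence
\begin{equation}\label{induced}
m_\sigma=\sum_{\gamma\in\Gamma}(\gamma_\sigma)_*\big(|\gamma_\sigma'|^tm_\sigma\big),\qquad\sum_{\gamma\in\Gamma}r_\gamma^t<\infty .
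\end{equation}
In particular $m_\sigma$ is carried by $Q\cap K^\circ$, and the facts recalled in \S\ref{thermo} apply to the system of blocks with the same exponent $t$.

We write $m=m_0$, and we extend $m$ to the other three quadrants by symmetry. Composition with $g$ on the left sends the identity to $j\alpha_1$, $j\alpha_n$ to $j\alpha_{n+1}$, and $j\beta_{n,k}$ to $j\beta_{n-1,k}$. Therefore the extended measure is conformal for $f$: we have $m(f(A))=\int_A|f'|^tdm$ whenever $f$ is injective on $A$.

\begin{Lemma}\label{balls}
We have $m(B(x,r))\lesssim r^{2t-2}$ for $x\in J$ and $r>0$.
\end{Lemma}

\begin{proof}
For $x=\pm\frac12$ this follows by summing (\ref{size}). In general let $x_n=f^n(x)$ and $r_n=r|(f^n)'(x)|$. Since $|f'|>1$ on $J\setminus\{\pm\frac12\}$, the sequence $(r_n)$ is nondecreasing, and there is a first $n$ with $|x_n-\frac12|\le100\,r_n$. If $n=0$, we are back to the first case.

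Suppose $n\ge1$. The postcritical set lies in $[\frac14,\frac12]$, whose distance from $x_{n-1}$ is at least $\frac12|x_{n-1}-\frac12|>50\,r_{n-1}$. So Koebe's theorem gives
$$m(B(x,r))\lesssim(r/r_{n-1})^t\,m(B(x_{n-1},4r_{n-1})).$$
Now $|x_{n-1}^2-\frac14|=|x_n-\frac12|\lesssim r_{n-1}$, so $x_{n-1}$ is within $O(r_{n-1})$ of $\frac12$ or $-\frac12$. The right-hand side is thus $\lesssim r^t\,r_{n-1}^{t-2}\le r^{2t-2}$.
\end{proof}

For $\sigma\in\Sigma\cup I$ we set
$$\Delta_\gamma(\sigma)=\inf_{z\in T_\gamma}\dist(\Phi(z)-\sigma,\Z),\qquad S_p(\sigma)=\sum_{\gamma\in\Gamma}r_\gamma^t\,\Delta_\gamma(\sigma)^{-p}.$$

\begin{Cor}\label{sums}
If $0<p<2t-2$, then $S_p$ is bounded on $\Sigma\cup I$.
\end{Cor}

\begin{proof}
By (\ref{harnack}), (\ref{avoid}) and (\ref{induced}), $S_p(\sigma)\asymp\int_Q\dist(\Phi-\sigma,\Z)^{-p}dm$. By (\ref{avoid}), the set of $z\in K\cap\overline Q$ with $\dist(\Phi(z)-\sigma,\Z)<r$ is covered by a bounded number of discs of radius $O(r)$ centered on $J$. Now use Lemma \ref{balls}.
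\end{proof}

\subsection{Transfer operators}
Let $\cB$ be the Banach space of families $F=(F_\gamma)_{\gamma\in\Gamma}$, where $F_\gamma(z,w)$ is defined on $T_\gamma\times T_\gamma$, holomorphic in $z$ and antiholomorphic in $w$, and
$$\|F\|=\sum_\gamma r_\gamma^t\sup|F_\gamma|<\infty .$$
We identify a function on $U\times U$ with the family of its restrictions. For $\xi,\xi'\in Y_0\cap\HH$ and $\sigma\in\Lambda$ let
$$\cN_\sigma F(\xi,\xi')=\sum_\gamma\dot\gamma(\xi,\sigma)^{t/2}\;\overline{\dot\gamma(\xi',\bar\sigma)^{t/2}}\;F_\gamma\big(\gamma(\xi,\sigma),\gamma(\xi',\bar\sigma)\big).$$
The two powers use the same branch of $\log\dot\gamma$, and \emph{the two arguments of $F_\gamma$ are to be exchanged when $\gamma$ is antiholomorphic}. Every term is then holomorphic in $(\xi,\bar\xi',\sigma)$.

By Lemma \ref{extension}, $\cN_\sigma F$ continues analytically in $\xi$ along all paths in $Y$ which avoid the integers. Locally uniformly in $\xi'$, every continuation is $O(\|F\|\dist(\xi,\Z)^{-a})$. Separating the singular blocks from the others, we have near $\xi=0$
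\begin{equation}\label{local}
\cN_\sigma F(\xi,\xi')=\xi^{-a}\,G_1^F(\sqrt\xi,\xi',\sigma)+G_0^F(\sqrt\xi,\xi',\sigma),
\end{equation}
where $G_0^F$ and $G_1^F$ are holomorphic in $(\sqrt\xi,\bar\xi',\sigma)$, linear in $F$, and locally $O(\|F\|)$.

For $\sigma\in\Sigma\cup I$ and $z,w\in U$ we define
$$\cM_\sigma F(z,w)=[\Phi'](z,w)\;\cN_\sigma F\big(\Phi(z)-\sigma,\Phi(w)-\bar\sigma\big),$$
by analytic continuation in $z$ from $z=0$. Note that $\im(\Phi(w)-\bar\sigma)\ge1$, so only the first variable can approach a singularity. For $(z,\sigma)$ in the simply connected set $(V\cap K^\circ)\times\Phi(V\setminus K)$ we may use (\ref{local}), with a holomorphic branch of $\log(\Phi(z)-\sigma)$. Indeed this is true when $\sigma$ lies in a disc contained in $\Sigma_0\cap\Phi(V)$, and the identity theorem does the rest.

\begin{Prop}\label{operator}
The operators $\cM_\sigma:\cB\to\cB$ are compact. They depend on $\sigma$ continuously in norm on $\Sigma\cup I$, and holomorphically on $\Sigma$. Their derivatives with respect to $\sigma$ satisfy
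\begin{equation}\label{cauchy}
\sup_{T_\gamma\times T_\gamma}|\cM_\sigma^{(l)}F|\lesssim\|F\|\,\Delta_\gamma(\sigma)^{-a-l},\qquad l=0,1,2 .
\end{equation}
\end{Prop}

\begin{proof}
Fix $\sigma\in\Sigma\cup I$ and $\gamma$. For $z,w\in T_\gamma$, the expression defining $\cM_\sigma F(z,w)$ continues holomorphically in the phase to a disc about $\sigma$ of radius comparable to $\Delta_\gamma(\sigma)$, on which it is $O(\|F\|\Delta_\gamma(\sigma)^{-a})$. At points $\sigma'\in\Sigma\cup I$ close enough to $\sigma$, this continuation equals $\cM_{\sigma'}F(z,w)$, since both are obtained by continuing in $z$ along a compact connected subset of $U$ containing $0$ and $T_\gamma$. Cauchy's estimates give (\ref{cauchy}). They also show that each component $F\mapsto(\cM_\sigma F)_\gamma$ has the stated regularity in $\sigma$. Each component is compact by Montel's theorem, because $T_\gamma\Subset U$.

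By (\ref{threshold}) we can choose $p$ with $a<p<2t-2$. For $\Gamma'\subset\Gamma$, H\"older's inequality gives
$$\sum_{\gamma\in\Gamma'}r_\gamma^t\Delta_\gamma(\sigma)^{-a}\le S_p(\sigma)^{a/p}\Big(\sum_{\gamma\in\Gamma'}r_\gamma^t\Big)^{1-a/p}.$$
By Corollary \ref{sums}, $\cM_\sigma$ is therefore the limit in norm, uniformly in $\sigma$, of its truncations to finitely many components.
\end{proof}

We shall use several times the following \emph{boundary uniqueness} principle, a consequence of Carath\'eodory's theorem and Schwarz reflection. If a function is holomorphic on the part of $\Sigma$ near a subarc of $I$, and extends continuously by zero to that subarc, then it vanishes near the subarc.

\begin{Prop}\label{eigen}
The number $1$ is an eigenvalue of $\cM_\sigma$ for all $\sigma\in\Sigma\cup I$. It is algebraically simple on a relatively open set $\Sigma'\cup I'$, where $\Sigma'\subset\Sigma$ is a domain containing $0$ and $I'$ is dense in $I$. On $\Sigma'\cup I'$ there are continuous families $h_\sigma\in\cB$ and $\nu_\sigma\in\cB^*$, holomorphic on $\Sigma'$, with the following properties.
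\begin{itemize}
\item[i-] $\cM_\sigma h_\sigma=h_\sigma$ and $\nu_\sigma\circ\cM_\sigma=\nu_\sigma$.
\item[ii-] $h_0(z,z)>0$ on $X\cap U$, and $\nu_0(F)=\sum_\gamma\int_Q|\gamma_0'|^tF_\gamma(\gamma_0,\gamma_0)\,dm$.
\item[iii-] For $\sigma\in\Sigma'$ near a given point of $I'$, $|\nu_\sigma(\cM_\sigma''h_\sigma)|\lesssim S_{a+1}(\sigma)^2$.
\end{itemize}
\end{Prop}

\begin{proof}
For real $\sigma$, the functional $F\mapsto\int\cM_\sigma F(z,z)\,dm_\sigma(z)$ is bounded, takes the value $1$ at $F=1$, and is invariant under $\cM_\sigma$ by (\ref{induced}). This is where (\ref{hyp}) is used. By compactness, $1$ is an eigenvalue.

Let $F$ be a generalized eigenvector of $\cM_0$ for the eigenvalue $1$. It lies in the range of $\cM_0$, so it is a single function, defined on a connected neighborhood of $(X\cup U)^2$. Such a function is determined by its restriction $F(z,z)$, $z\in X$. On these restrictions $\cM_0$ acts as the operator $\cL$ of the system of blocks. Since $\cL^p$ converges to a projection of rank one, the eigenvalue is simple at $\sigma=0$.

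Near any point of $\Sigma\cup I$, restrict $\cM_\sigma$ to the range of the Riesz projection $\Pi_\sigma$ associated with a small circle about $1$. The characteristic polynomial of this restriction has coefficients which are continuous in $\sigma$ and holomorphic in $\Sigma$. So the set where $1$ has multiplicity at least $l$ is closed in $\Sigma\cup I$ and analytic in $\Sigma$. For $l=1$ it contains a real interval, hence it is all of $\Sigma\cup I$. For $l=2$ it omits $0$. It is then discrete in $\Sigma$, and by boundary uniqueness it contains no subarc of $I$. Its complement is $\Sigma'\cup I'$.

On this complement $\Pi_\sigma$ is the projection of rank one for the eigenvalue $1$. Define $\nu_0$ by ii-, and put $h_\sigma=\Pi_\sigma1$ and $\nu_\sigma=\nu_0\circ\Pi_\sigma$. Then i- and ii- hold. Differentiating $\cM_\sigma h_\sigma=h_\sigma$ twice and applying $\nu_\sigma$, we find
$$\nu_\sigma(\cM_\sigma''h_\sigma)=-2\,\nu_\sigma(\cM_\sigma'h_\sigma').$$
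Near a point of $I'$ the resolvent is bounded on a fixed circle about $1$, so $\|h_\sigma'\|\lesssim\|\cM_\sigma'\|$. Finally $\|\cM_\sigma'\|\lesssim S_{a+1}(\sigma)$ by (\ref{cauchy}).
\end{proof}

\section{Controlling the singularity}
We are going to compute the leading term of $\nu_\sigma(\cM_\sigma''h_\sigma)$ as $\sigma$ tends to suitable points of $I'$. It is a product of two factors, and we begin with the one that comes from $h_\sigma$.

\subsection{The coefficient of the singularity}
With the notation of (\ref{local}), let
$$G(\sigma,y)=G_1^{h_\sigma}(0,i\bar y,\sigma),\qquad\sigma\in\Sigma'\cup I',\quad\re y>0,\quad|y|<R .$$
This function is continuous, holomorphic in $y$, and holomorphic in $\sigma\in\Sigma'$.

\begin{Prop}\label{coefficient}
The function $\sigma\mapsto G(\sigma,2\im\sigma)$ does not vanish identically on any subarc of $I'$.
\end{Prop}

\begin{proof}
By dominated convergence and Proposition \ref{eigen},
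$$\lim_{y\searrow0}y^a|G(0,y)|=\sum_{\gamma\ \mathrm{singular}}|C_\gamma(0,0)|^t\,h_0\big(\gamma(0,0),\gamma(0,0)\big)>0 .$$
So $G$ is not identically zero on $\Sigma'$. Suppose that $G(\sigma,2\im\sigma)=0$ on an open subarc. By boundary uniqueness, $G(\sigma,\cdot)$ cannot be the zero function at all points of this subarc. Choose a point $\sigma_1$ of it where the order $l\ge1$ of the zero $y=2\im\sigma$ is least. Then $\partial_y^{l-1}G(\sigma,2\im\sigma)=0$ on the whole subarc, and at $\sigma_1$ this zero is simple.

For $\sigma\in\Sigma\cup I$ near $\sigma_1$, the function $\partial_y^{l-1}G(\sigma,\cdot)$ has therefore a unique zero $y(\sigma)$ near $2\im\sigma_1$. It is continuous in $\sigma$, holomorphic in $\Sigma$, and equal to $2\im\sigma$ on $I$. So both $y(\sigma)$ and $\sigma-\frac i2y(\sigma)$ are real on $I$ near $\sigma_1$. Compose them with a Riemann map $\HH\to\Phi(V\setminus K)$. By reflection both compositions extend holomorphically across a real interval, and hence so does the Riemann map. Then $J$ contains an analytic arc, which is false.
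\end{proof}

\subsection{Rescaling near a preperiodic phase}
The letter $\alpha_1$ fixes the point $p_*=-\frac12+i\in J\cap Q$, which has period $2$ under $f$. The map $\varrho=\alpha_1^2$ is holomorphic on $\Omega$, with $\varrho'(p_*)=\frac15$. Its Koenigs coordinate
$$\chi=-\bar p_*\lim_{n\to\infty}5^n(\varrho^n-p_*)$$
is univalent on $\Omega$ and satisfies $\chi\circ\varrho=\chi/5$. Since $|p_*|=\sqrt5/2$, Lemma \ref{explicit} gives
\begin{equation}\label{halfplane}
\re\chi\ge0\quad\mbox{on }K\cap\Omega .
\end{equation}
Let $v$ be an ordinary word. If a block $\gamma$ does not begin with $v$, then $T_\gamma$ contains points of $Q\setminus v(Q)$, by Lemma \ref{tiling}. By (\ref{harnack}), all these sets $T_\gamma$ stay at a definite distance from $v(p_*)$.

In particular, let $\Gamma_0$ be the set of blocks that do not begin with $\varrho$. Then $|\chi|\asymp1$ on $T_\gamma$ for $\gamma\in\Gamma_0$. For $s>0$ we define $\Theta_s\in\cB$ to be
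$$\Theta_s(z,w)=[\chi'](z,w)\sum_{q\in\Z}5^{-qt}\big(5^{-q}\chi(z)+s\big)^{-b}$$
on the components indexed by $\Gamma_0$, and zero on the others. We use the principal branch of the power. The series converges because $0<t<b$.

\begin{Prop}\label{product}
Let $v$ be an ordinary word such that $\tau=\Phi(v(p_*))\in I'$. Then
$$G(\tau,2\im\tau)\;\nu_\tau(\Theta_s)=0\qquad\mbox{for all }s>0 .$$
\end{Prop}

\begin{proof}
Replacing $v$ with $v\alpha_1$ if necessary, we may assume that $v$ is holomorphic. Let $A=\Phi\circ v\circ\chi^{-1}$, which is univalent on $\chi(\Omega)$, and let $\sigma_n=A(-5^{-n}s)$. Then $\sigma_n\to\tau$, and $\sigma_n\in\Sigma'\cap\Phi(V\setminus K)$ for large $n$ by (\ref{halfplane}). In this proof constants may depend on $v$ and $s$.

We first estimate $\Delta_\gamma(\sigma_n)$. Since $v(p_*)\in Q$, none of the points $\tau+p$ with $p\in\Z\setminus\{0\}$ lies in $\Phi(X)$. So only the integer $0$ matters. If $\gamma$ does not begin with $v$, then $\Delta_\gamma(\sigma_n)\asymp1$. Every other block belongs to exactly one of the sets $v\varrho^l\Gamma_0$, $l\ge0$. For $z\in T_\gamma$ with $\gamma\in\Gamma_0$ we have
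\begin{equation}\label{diff}
\Phi(v\varrho^l(z))-\sigma_n=A(5^{-l}\chi(z))-A(-5^{-n}s),
\end{equation}
whose modulus is comparable to $5^{-\min(l,n)}$ by (\ref{halfplane}). The sum of $r_\gamma^t$ over $v\varrho^l\Gamma_0$ is comparable to $5^{-lt}$. Therefore
$$S_p(\sigma_n)\lesssim n\,5^{n\max(p-t,0)}.$$
Put $R_n=5^{n(b-t)}$. Since $b>t$ and $2(a+1-t)<b-t$, both $S_{a+1}(\sigma_n)^2$ and $S_{a+3/2}(\sigma_n)$ are $o(R_n)$.

Choose a Jordan neighborhood $V_1\subset V\cap v(Q)$ of $v(p_*)$ such that $V_1\cap K^\circ$ is connected. Choose $l_0$ so that $T_\gamma\subset V_1$ for $\gamma\in v\varrho^l\Gamma_0$ and $l\ge l_0$. On these components define
$$F_n(z,w)=[\Phi'](z,w)\,(\Phi(z)-\sigma_n)^{-b}\;G_1^{h_{\sigma_n}}\big(0,\Phi(w)-\bar\sigma_n,\sigma_n\big),$$
and let $F_n=0$ on the others. Differentiating (\ref{local}) twice, we see that $\cM_{\sigma_n}''h_{\sigma_n}-a(a+1)F_n$ is $O(\Delta_\gamma(\sigma_n)^{-a-3/2})$ on the former components. On the others it is bounded, by (\ref{cauchy}). So its norm is $o(R_n)$, and Proposition \ref{eigen} iii- gives
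\begin{equation}\label{small}
\nu_{\sigma_n}(F_n)=o(R_n).
\end{equation}

Now let $\omega$ be a holomorphic ordinary word. By the chain rule, $\cM_\sigma F$ does not change if we delete the component $F_{\omega\gamma}$ and add $[\omega'](z,w)F_{\omega\gamma}(\omega(z),\omega(w))$ to $F_\gamma$. Neither does $\nu_\sigma(F)=\nu_\sigma(\cM_\sigma F)$. Hence $\nu_{\sigma_n}(F_n)=\nu_{\sigma_n}(\widetilde F_n)$, where $\widetilde F_n$ is carried by $\Gamma_0$ and is given there by
$$\widetilde F_n(z,w)=\sum_{l\ge l_0}[(v\varrho^l)'](z,w)\,F_n\big(v\varrho^l(z),v\varrho^l(w)\big).$$
Write $l=n+q$ and let $n\to\infty$ with $q$ fixed. The following hold uniformly on the components indexed by $\Gamma_0$:
$$[(\Phi\circ v\varrho^l)']=5^{-lt}|A'(0)|^t\,[\chi']\,(1+o(1)),$$
the quantity (\ref{diff}) is $5^{-n}A'(0)(5^{-q}\chi(z)+s)(1+o(1))$, and the factor $G_1$ tends to $G(\tau,2\im\tau)$. Because $V_1\cap K^\circ$ is connected, the branch of $(\Phi-\sigma_n)^{-b}$ affects all terms by one and the same factor $c_n$ of modulus $1$. The term of index $q$ is $O(R_n\min(5^{-qt},5^{q(b-t)}))$. So by dominated convergence
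$$R_n^{-1}\widetilde F_n=c_n\,|A'(0)|^{t-b}\,G(\tau,2\im\tau)\,\Theta_s+o(1)\quad\mbox{in }\cB .$$
Since $\nu_{\sigma_n}\to\nu_\tau$ in norm, the result follows from (\ref{small}).
\end{proof}

\subsection{The integral at the phase $0$}
To deal with the second factor we need the following lemma, proved in the second appendix. Recall that $u=z-\frac12$.

\begin{Lemma}\label{cusp}
Let $\vartheta$ be a smooth real function of $u$, supported in a small enough disc about $0$, with $\vartheta(0)>0$. Then $\int\vartheta(u)(u-s)^{-6}\,dm$ is unbounded as $s\searrow0$.
\end{Lemma}

\begin{Prop}\label{nonzero}
There is $s>0$ such that $\nu_0(\Theta_s)\ne0$.
\end{Prop}

\begin{proof}
We have $\nu_0(\Theta_s)=\int(\zeta+s)^{-b}\,d\hat m(\zeta)$, where
$$\hat m=\sum_{q\in\Z}5^{-qt}\,(5^{-q}\chi)_*\big(|\chi'|^t\,m|_{Q\setminus\varrho(Q)}\big).$$
This measure is supported in $\{\re\zeta\ge0\}$, and $\hat m(B(0,r))\lesssim r^t$. The terms with $q<0$ give no mass to $\chi(Q)$. By conformality, those with $q\ge0$ add up to $\chi_*(|\chi'|^tm|_Q)$.

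Suppose that $\nu_0(\Theta_s)=0$ for all $s>0$. We differentiate four times in $s$, and then use
$$\int_0^\infty x^{a-1}(\zeta+s+x)^{-a-6}\,dx=\mathrm B(a,6)\,(\zeta+s)^{-6},$$
where $\mathrm B$ is the Beta function. This shows that $\int(\zeta-w)^{-6}d\hat m(\zeta)=0$ for all $w<0$. The domain $\chi(Q\setminus K)$ misses the support of $\hat m$ and contains all small negative numbers. So this integral vanishes for all $w\in\chi(Q\setminus K)$.

The point $x_1=\alpha_2(-\frac12)$ lies in $Q$, and $f^3(x_1)=\frac12$. Let $\kappa(u)=\chi(f^{-3}(\frac12+u))$, with the inverse branch that sends $\frac12$ to $x_1$. Near $\kappa(0)$ we have $\hat m=\kappa_*(|\kappa'|^tm)$, and $\kappa(s)\in\chi(Q\setminus K)$ for small $s>0$. Let $\vartheta$ be the product of $|\kappa'|^t$ with a smooth cutoff equal to $1$ near $0$, and put
$$\mathcal C(w)=\int\frac{\vartheta(u)}{\kappa(u)-w}\,dm .$$
By what precedes, along the curve $w=\kappa(s)$, $s>0$, the fifth derivative of $\mathcal C$ agrees with a function holomorphic near $\kappa(0)$. The same is then true of $\mathcal C$. But
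$$\frac{\kappa'(s)}{\kappa(u)-\kappa(s)}-\frac1{u-s}$$
is holomorphic in $(u,s)$ near $(0,0)$. So $s\mapsto\int\vartheta(u)(u-s)^{-1}dm$ extends holomorphically from $s>0$ to a neighborhood of $0$. Its fifth derivative is then bounded, which contradicts Lemma \ref{cusp}.
\end{proof}

\subsection{Proof of the main result}
In view of Propositions \ref{eightsevenths} and \ref{formulas}, Theorem \ref{main} reduces to the following statement.

\begin{Th}
The function $D$ is not constant.
\end{Th}

\begin{proof}
Assume (\ref{hyp}), and take $s$ as in Proposition \ref{nonzero}. Since $x_*\in J\cap\overline Q$, the set $I'\cap\Phi(Q)$ contains an arc. By Proposition \ref{coefficient} it contains an open arc $I''$ on which $G(\sigma,2\im\sigma)\ne0$.

The iterated preimages of $p_*$ are dense in $J$. By the observation at the end of \S\ref{thermo}, those which lie in $Q$ are of the form $v(p_*)$ with $v$ ordinary. So Proposition \ref{product} shows that $\nu_\sigma(\Theta_s)=0$ on a dense subset of $I''$, and by continuity on all of $I''$. The function $\sigma\mapsto\nu_\sigma(\Theta_s)$ is holomorphic on the domain $\Sigma'$. By boundary uniqueness it vanishes identically, and in particular at $\sigma=0$. This contradicts the choice of $s$.
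\end{proof}

\section{Appendices}
\subsection{Explicit estimates and the lower bound for $D$}
This appendix does not use (\ref{hyp}).

\subsubsection{Proof of Lemma \ref{explicit}}
Let $M=\max_K|z|$. For $p\in K$ we have $(|p|^2-\frac14)^2+(\re p)^2=|f(p)|^2\le M^2$. By the Cauchy--Schwarz inequality,
$$|p-\tfrac14|^2=(|p|^2-\tfrac14)-\tfrac12\re p+\tfrac5{16}\le\tfrac{\sqrt5}2M+\tfrac5{16}.$$
Taking $p=f(z)$ with $|z|=M$, we get $M^4\le\frac{\sqrt5}2M+\frac5{16}$, that is, $M\le\frac{\sqrt5}2$.

The logarithm of the B\"ottcher coordinate maps $\HH\setminus K$ onto the half-strip $\{\re\zeta>0,\ 0<\im\zeta<\pi\}$, and conjugates $g$ to $\zeta\mapsto\zeta/2$. So the space of $g$-orbits in $\HH\setminus K$ is an annulus of modulus $\pi/(2\log2)$. The map $e^{2\pi i\Phi}$ embeds this annulus in the unit disc, with the unit circle as outer boundary. For $z\in K\cap\Omega$, the image separates the unit circle from $0$ and from $e^{2\pi i\Phi(z)}$. Gr\"otzsch's inequality gives
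$$\frac\pi{2\log2}\le\frac1{2\pi}\log\frac4{|e^{2\pi i\Phi(z)}|},\qquad\mbox{so}\qquad\im\Phi(z)\ge\frac\pi{2\log2}-\frac{\log2}{\pi}>2 .$$

In the coordinate $q=e^{2\pi i\xi}$, the map $E$ becomes a univalent map $\widetilde E$ of the unit disc, with $\widetilde E(0)=0$ and $|\widetilde E'(0)|=e^{-2\pi^2}$. By the one-quarter theorem, $E(\HH)$ contains the half-plane $\{\im\xi>\pi+\frac{\log2}\pi\}$. Since $E(\HH)\subset\Phi(Q')$ is disjoint from $\Phi(\overline Q)$, and $\pi+\frac{\log2}\pi<3.4$, this completes ii-. Finally $E'=q\widetilde E'/\widetilde E$, and Koebe's estimates give
$$|\im E(\xi)-\im\xi-\pi|\le\frac1\pi\log\frac1{1-|q|},\qquad\big|\log|E'(\xi)|\big|\le\log\frac{1+|q|}{1-|q|},$$
which imply iii-. \qed

\subsubsection{Three lower bounds}
In this paragraph $t=\frac87$. We use the coordinate $W=\frac{1+2z}{1-2z}=-\frac1u-1$. It preserves $\HH$, satisfies $dW/dz=u^{-2}$, and conjugates $f$ to $W\mapsto W+1+1/W$.

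\begin{Lemma}\label{A1}
We have $|\Phi'|\ge\frac15$ on $K\cap\overline Q$.
\end{Lemma}

\begin{proof}
Let $z_n=g^n(z_0)$ with $z_0\in K\cap\overline Q$. Put $x_n=\re z_n$, $W_n=W(z_n)$ and $s_n=-\re W_n$. By (\ref{fatou}),
\begin{equation}\label{prod}
\frac1{|\Phi'(z_0)|}=4|z_1||z_2||z_2-\tfrac12|^2\prod_{n\ge3}|1-W_n^{-2}| .
\end{equation}
For $n\ge1$ we have $x_n\ge0$ and $|z_n|^2=|z_{n-1}-\frac14|$, so by induction $\frac12\le|z_n|\le\frac{\sqrt5}2$. Also
\begin{equation}\label{xn}
2x_n^2=|z_{n-1}-\tfrac14|+x_{n-1}-\tfrac14 .
\end{equation}
Let $r=|z_2|^2$. Then $\frac14\le r\le\frac{\sqrt{21}}4<1.146$, and (\ref{xn}) gives
$$|z_2-\tfrac12|^2\le r+\tfrac14-\sqrt{(r-\tfrac14)/2}<0.727,$$
where by convexity it suffices to check the two endpoints. So the factor in front of the product in (\ref{prod}) is less than $3.5$.

Let $n\ge2$. If $x_{n-1}\le\frac14$ then $|z_{n-1}-\frac14|^2\ge\frac3{16}$, and otherwise $|z_{n-1}-\frac14|\ge\frac14$. In both cases (\ref{xn}) gives $x_n\ge\frac14$. For $n\ge3$ it follows that $2x_n\ge\sqrt2|z_n|\ge|z_n|^2+\frac14$, which means that $|W_n|^2\ge3$.

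Now $s_1\ge0$, $|W_2|\ge1$ and $s_n(1+|W_n|^{-2})=s_{n-1}+1$. Hence $s_2\ge\frac12$, $s_3\ge1$ and $s_4\ge\frac32$. If $s_{n-1}\ge\frac32$, then $s_n>1$ and $s_n+1/s_n\ge s_{n-1}+1$, so $s_n\ge2$ and $s_n\ge s_{n-1}+\frac12$. Thus $2s_n\ge n-1$ for all $n\ge1$. For $n\ge3$ this gives
$$|1-W_n^{-2}|^2=1+\frac2{|W_n|^2}-\frac{4s_n^2-1}{|W_n|^4}\le1+\frac1{4s_n^2-1}\le\frac{(n-1)^2}{(n-1)^2-1}.$$
The product in (\ref{prod}) is therefore at most $\sqrt2$, and $3.5\sqrt2<5$.
\end{proof}

Let $X_0=K\cap\overline Q\cap\overline B(-\frac12,\frac18)$.

\begin{Lemma}\label{A2}
Let $\sigma\in\R$ and $z\in K\cap\overline Q$. Then $\beta_{n,k}(z)\in X_0$ for $k\ge2$, and
$$\sum_{k\ge2}\sum_{n\in\Z}|\beta_{n,k}'(z)|^t>0.19 .$$
\end{Lemma}

\begin{proof}
Fix $k\ge2$. Put $\xi=E_\sigma^k(\Phi(z)-\sigma)$, $y=\im\xi$ and $y'=\im E(\xi)$. By Lemma \ref{explicit},
$$y\ge8,\qquad3\le y'-y\le3.15,\qquad y'\le13+(k-2)\pi,$$
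and the derivative of $E_\sigma^k$ at $\Phi(z)-\sigma$ has modulus at least $0.999$.

Let $W_n=W(\Psi(\xi+n))$. Then $\im W_{n+1}=(1-|W_n|^{-2})\im W_n$. By (\ref{fatou}), $\im W_n$ decreases from $y'$ to $y$ as $n$ runs through $\Z$, and $dW_n/d\xi\to1$ as $n\to+\infty$. In particular $|\Psi(\xi+n)-\frac12|\le1/y\le\frac18$, which is the first claim. Moreover
$$\Big|\frac{dW_n}{d\xi}\Big|=\prod_{l\ge n}|1-W_l^{-2}|^{-1}\ge\prod_{l\ge n}(1-|W_l|^{-2})\ge\frac y{y'} .$$
So $|\Psi'(\xi+n)|\ge(y/y')(x_n^2+y'^2)^{-1}$, where now $x_n=\re W_n+1$. These numbers increase from $-\infty$ to $+\infty$, with steps at most $1+\frac1{2y}$. Let $C_0=\int_\R(1+x^2)^{-t}dx$. Jensen's inequality for the Cauchy distribution gives $C_0\ge4^{-1/7}\pi>2.57$. Comparing the sum with an integral, we obtain
\begin{align*}
\sum_n|\Psi'(\xi+n)|^t&\ge C_0\,y'^{\,1-2t}\Big(\frac y{y'}\Big)^t\Big(1-\frac1{2y}-\frac1{C_0y'}\Big)\\
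&\ge C_0\,y'^{\,1-2t}\Big(1-\frac{3.6}{y'}\Big)\Big(1-\frac{1.1}{y'}\Big)\ge2.57\,y'^{\,-9/7}\Big(1-\frac5{y'}\Big).
\end{align*}
The last expression decreases for $y'\ge9$. Its sum over $k\ge2$ is thus at least
$$\frac{2.57}\pi\int_{13}^\infty x^{-9/7}\Big(1-\frac5x\Big)dx=\frac{2.57}\pi\,13^{-2/7}\Big(\frac72-\frac{35}{117}\Big)>1.25 .$$
We conclude with Lemma \ref{A1}, since $1.25\,(0.999/5)^{8/7}>0.19$.
\end{proof}

\begin{Lemma}\label{A3}
For $z\in X_0$, the sum of $|v'(z)|^t$ over all ordinary words, the empty one included, is at least $5.8$.
\end{Lemma}

\begin{proof}
The product of the roots of $f^n(p)=z$ has modulus $|z-f^n(0)|$. So the geometric mean of $|(f^l)'|$ over $f^{-l}(z)$ equals
$$2^l\prod_{n=1}^l|z-f^n(0)|^{2^{-n}}\le2^l\,(\tfrac78)^{1/2}(\tfrac98)^{1/2}\le2^l .$$
We use the observation at the end of \S\ref{thermo}, extended to $\overline Q$ by continuity, and the inequality between arithmetic and geometric means. The sum is at least $1+\sum_{l\ge1}2^{l-1}2^{-lt}=1+\frac12(2^{1/7}-1)^{-1}>5.8$.
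\end{proof}

\subsubsection{Proof of Proposition \ref{eightsevenths}}
Consider the words $\omega=\beta_{n,k}v$ with $k\ge2$ and $v$ ordinary. They map the compact set $X_0$ into itself, and distinct sequences of them give distinct words. By Lemmas \ref{A2} and \ref{A3}, $\sum|\omega'|^{8/7}>5.8\times0.19>1.1$ on $X_0$. By compactness there are finitely many of these words, and an exponent $t'>\frac87$, for which $\sum|\omega'|^{t'}>1$ on $X_0$. Then $\sum|\omega'|^{t'}$, taken over all words of the system, diverges. So $P_\sigma(t')\ge0$, and $D(\sigma)\ge t'$. \qed

\subsection{Estimates of a sum near the parabolic point}
We prove Lemma \ref{cusp}. Here $t=D(0)\in(1,2)$. In Fatou coordinates the measure $m$ is nearly periodic with respect to a lattice, and we shall apply the Euler--Maclaurin formula. The main term suffices unless $t=\frac32$. In that case the boundary term decides.

Fix a smooth function $\phi\ge0$ with support in $(1,2)$, not identically zero, and let
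$$Z(u)=\int\phi(s)(u-s)^{-6}\,ds .$$
The restriction of $Z$ to $\HH$ is smooth up to $\R$, with $|Z^{(l)}(u)|\lesssim(1+|u|)^{-6-l}$, and $Z$ is positive on the negative axis. Rotating the path of integration, we get for $0<p<6$ and $0\le\theta\le\pi$
\begin{equation}\label{mellin}
\int_0^\infty Z(-re^{-i\theta})\,r^{p-1}dr=e^{ip\theta}\mu_p,\qquad\mbox{where }\mu_p>0 .
\end{equation}
For $\delta>0$ and $u\in\overline\HH$ put $\varphi(u)=(\vartheta(u)+\vartheta(\bar u))\re Z(u/\delta)$. If the integral in Lemma \ref{cusp} were bounded, Fubini's theorem and the symmetry of $m$ would give
\begin{equation}\label{false}
\int_\HH\varphi\,dm=\re\int\vartheta(u)Z(u/\delta)\,dm=O(\delta^6)\qquad\mbox{as }\delta\to0 .
\end{equation}
We show that this is false.

Using a smooth partition of unity in $\arg u$, write $\varphi=\varphi_r+\varphi_a$, where $\varphi_r$ is supported in $\{\arg u\le\frac{2\pi}3\}$ and $\varphi_a$ in $\{\arg u\ge\frac\pi3\}$. Let
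$$\Xi=\big(\varphi_r|\Phi'|^{-t}\big)\circ\Phi^{-1}+\big(\varphi_a|\Phi_a'|^{-t}\big)\circ\Phi_a^{-1},$$
each term being extended by zero to $\overline\HH$. This function is smooth. By (\ref{fatou}), its derivatives of order $l\le2$ are
$$O\big(|\xi|^{-2t-l}\min(1,\delta|\xi|)^6\big)=O\big((|\xi|+1/\delta)^{-2t-l}\big).$$

For $z\in K\cap Q$ put $\xi_k=E^k(\Phi(z))$ and $c_k=|(E^k)'(\Phi(z))|^t$. In the coordinate $\Phi$, the points $j\alpha_n(z)$ and $j\beta_{n,k}(z)$ are $\xi_0-n$ and $\xi_{k+1}+n$. In the coordinate $\Phi_a$, the point $j\beta_{n,k}(z)$ is $\xi_k+n$. If the support of $\vartheta$ is small, then $\varphi_a$ vanishes at the points $j\alpha_n(z)$, and the first term of $\Xi$ vanishes at $\xi_0+n$ for $n\ge0$. So conformality gives
\begin{equation}\label{lattice}
\int_\HH\varphi\,dm=\int_Q|\Phi'(z)|^t\sum_{k\ge0}c_k\sum_{n\in\Z}\Xi(\xi_k+n)\;dm(z).
\end{equation}
By Lemma \ref{explicit}, $\im\xi_k-k\pi$ and $c_k$ converge geometrically, uniformly in $z$, to limits $y_\infty$ and $c_\infty$, and
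\begin{equation}\label{numbers}
y_\infty\ge1.99,\qquad c_\infty\ge0.99,\qquad\sum_k|c_k-c_\infty|\le0.01 .
\end{equation}

Let $H(y)=\int_\R\Xi(x+iy)\,dx$. Then $|H^{(l)}(y)|\lesssim(y+1/\delta)^{1-2t-l}$ for $l\le2$. The Euler--Maclaurin formula gives
$$\sum_n\Xi(\xi_k+n)=H(\im\xi_k)+O\big((k+1/\delta)^{-2t-1}\big),$$
$$\sum_{k\ge0}H(y_\infty+k\pi)=\frac1\pi\int_0^\infty H(y)\,dy+\Big(\frac12-\frac{y_\infty}\pi\Big)H(0)+O(\delta^{2t}).$$
Since $H'=O(\delta^{2t})$, we also have
$$\sum_kc_kH(\im\xi_k)=c_\infty\sum_kH(y_\infty+k\pi)+H(0)\sum_k(c_k-c_\infty)+O(\delta^{2t}).$$
Inserting all this in (\ref{lattice}), we obtain
\begin{equation}\label{expansion}
\int_\HH\varphi\,dm=M_0\int_0^\infty H(y)\,dy+M_1H(0)+O(\delta^{2t}),
\end{equation}
where $M_0=\frac1\pi\int_Qc_\infty|\Phi'|^tdm>0$ and, by (\ref{numbers}),
$$M_1=\int_Q\Big(c_\infty\Big(\frac12-\frac{y_\infty}\pi\Big)+\sum_k(c_k-c_\infty)\Big)|\Phi'|^t\,dm<0 .$$

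It remains to return to the variable $u$. Both $|\Phi'|$ and $|\Phi_a'|$ are equal to $|u|^{-2}(1+\re u+O(|u|^2))$. The function $\vartheta(u)+\vartheta(\bar u)$ has no linear term in $\im u$. So there is a real constant $C$ such that
\begin{align*}
\int_0^\infty H(y)\,dy&=\int_\HH\big(2\vartheta(0)+C\re u+O(|u|^2)\big)\,|u|^{2t-4}\re Z(u/\delta)\,dA(u),\\
H(0)&=\int_\R\big(2\vartheta(0)+O(|u|)\big)\,|u|^{2t-2}\re Z(u/\delta)\,du .
\end{align*}
By (\ref{mellin}) these are
\begin{align*}
\int_0^\infty H(y)\,dy={}&2\vartheta(0)\,\mu_{2t-2}\,\frac{\sin((2t-2)\pi)}{2t-2}\,\delta^{2t-2}\\
&-C\mu_{2t-1}\,\delta^{2t-1}\int_0^\pi\cos((2t-1)\theta)\cos\theta\,d\theta+O(\delta^{2t}),\\
H(0)={}&2\vartheta(0)\,\mu_{2t-1}\big(1+\cos((2t-1)\pi)\big)\,\delta^{2t-1}+O(\delta^{2t}).
\end{align*}
If $t\ne\frac32$, the sine is not zero, and (\ref{expansion}) has modulus comparable to $\delta^{2t-2}$. If $t=\frac32$, the sine and the integral in $\theta$ both vanish, and (\ref{expansion}) equals $4\vartheta(0)\mu_2M_1\delta^2+O(\delta^3)$ with $M_1\ne0$. In both cases (\ref{false}) fails, and Lemma \ref{cusp} is proved. \qed

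\end{document}
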